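\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\bu}{\mathbf u}
\newcommand{\bh}{\mathbf h}
\newcommand{\bl}{\mathbf l}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{Progressions of Primes With Difference $\lfloor p^c\rfloor$ for Every Noninteger $c>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a noninteger $c>1$ and a length $k\ge2$. Writing $\Lambda$ for the von Mangoldt function, we prove that
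\[
\sum_{m\le M}\Lambda(m)\sum_{x\le M^c}\prod_{j=0}^{k-1}\Lambda\bigl(x+j\floor{m^c}\bigr)=(\Sing_k+o(1))M^{1+c},
\]
where $\Sing_k>0$ is the constant in the Green--Tao asymptotic. Thus the primes contain arbitrarily long progressions whose difference is $\floor{p^c}$ with $p$ prime. The existence statement extends to every positive Hardy field function of polynomial growth that diverges from all rational polynomials. Both results come from a Hardy--Littlewood asymptotic for almost all shifts in a Hardy field pattern, with a saving of any power of the logarithm. The main ingredient is control of such patterns by a global Gowers norm. It is obtained by repeated polynomial approximation on short intervals, and it also gives cancellation in the corresponding M\"obius correlations.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Green and Tao \cite{GT08} states that the primes contain arithmetic progressions of every length. Their later work, together with that of Green, Tao and Ziegler \cite{GT10,GT12,GTZ12}, gives the count
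\[
\sum_{x,d\le N}\prod_{j=0}^{k-1}\Lambda(x+jd)=(\Sing_k+o(1))N^2,\qquad
\Sing_k:=\prod_{p\le k}\frac1p\Bigl(\frac p{p-1}\Bigr)^{k-1}\prod_{p>k}\Bigl(1-\frac{k-1}p\Bigr)\Bigl(\frac p{p-1}\Bigr)^{k-1}.
\]

The difference $d$ can also be confined to a sparse polynomial sequence. Tao and Ziegler \cite{TZ08} transferred the Bergelson--Leibman theorem \cite{BL96} to the primes. In \cite{TZ18} they counted the prime patterns $x+P_1(m),\dots,x+P_k(m)$ for integer polynomials whose pairwise differences have a common degree. Matthiesen, Ter\"av\"ainen and Wang \cite{MTW} obtained error terms for this count that save any power of the logarithm.

For sets of positive density, much more general differences are allowed. Frantzikinakis and Wierdl \cite{FW09} showed that the difference in Szemer\'edi's theorem may be taken of the form $\floor{m^c}$, or $\floor{a(m)}$ for a large class of Hardy field functions $a$; see also \cite{Fr10}. Koutsogiannis and Tsinas \cite{KT} showed that $m$ may moreover be taken prime. These results say nothing about progressions \emph{inside} the primes. As far as we know, that question goes back to \cite{FW09} and has remained open.

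Fourier analysis is available for progressions of length three. When $c$ is close enough to $1$, one can compare the set $\{\floor{m^c}\}$ with a smooth weight directly. For recent results on dense sets with $c$ near $1$, see Daskalakis \cite{Das} and Mousavi \cite{Mou1,Mou2}. Here we treat all lengths and all exponents.

A \emph{Hardy field} is a field of germs of real functions at $+\infty$ that is closed under differentiation. We call a tuple $\mathbf d=(d_1,\dots,d_k)$ of integer sequences, $k\ge2$, a \emph{pattern of size $a$} if the following holds. There are $a,a_1,\dots,a_k$ in one Hardy field, with $a>0$ and $a_1=d_1=0$, and constants $0<\eps<1$, $C\in\N$ and $0=\lambda_1<\dots<\lambda_k$, such that
\begin{equation}\label{eq:pattern}
t^\eps\lesssim a(t)\lesssim t^C,\qquad a_j(t)=\lambda_ja(t)+O\bigl(a(t)t^{-\eps}\bigr),\qquad d_j(m)=a_j(m)+O(1).
\end{equation}
The main example is $d_j(m)=(j-1)\floor{a(m)}$, where $a(t)$ may be $t^c$, $t\log t$ or $\sqrt2\,t^2+\log\log t$. Another is $(0,\floor{m^{5/2}},\floor{\pi m^{5/2}+m^2})$. Integer polynomials of one degree with distinct positive leading coefficients are also included.

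For a tuple $\mathbf n$ of $k$ distinct integers, let $\nu_p(\mathbf n)$ be the number of classes it occupies modulo $p$. Its singular series is
\[
\Sing(\mathbf n):=\prod_p\beta_p(\mathbf n),\qquad \beta_p(\mathbf n):=\Bigl(1-\frac{\nu_p(\mathbf n)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-k}.
\]

\begin{theorem}\label{t:main}
Let $\mathbf d$ be a pattern of size $a$, and let $A>0$. For all large $M$ and all $a(M)\le X\le a(M)(\log M)^A$,
\[
\sum_{M<m\le2M}\Bigl|\sum_{x\le X}\prod_{j=1}^k\Lambda\bigl(x+d_j(m)\bigr)-\Sing(\mathbf d(m))X\Bigr|\lesssim_{\mathbf d,A}\frac{MX}{(\log M)^A}.
\]
\end{theorem}

Because of the absolute values and the size of the saving, $m$ can be restricted to the primes. This gives two corollaries.

\begin{corollary}\label{c:exist}
Let $a$ be a positive Hardy field function of at most polynomial growth. Suppose that $|a(t)-P(t)|\to\infty$ for every $P\in\mathbb Q[t]$. Then, for each $k\ge2$, there are infinitely many primes $p$ such that $\floor{a(p)}$ is the common difference of a $k$-term progression of primes.
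\end{corollary}

\begin{corollary}\label{c:count}
For every noninteger $c>1$ and every $k\ge2$,
\[
\sum_{m\le M}\Lambda(m)\sum_{x\le M^c}\prod_{j=0}^{k-1}\Lambda\bigl(x+j\floor{m^c}\bigr)=(\Sing_k+o(1))M^{1+c}.
\]
\end{corollary}

When a M\"obius factor is present, the main term disappears.

\begin{theorem}[M\"obius correlations]\label{t:mobius}
Let $\vartheta_1,\dots,\vartheta_k\in\{\mu,\Lambda\}$, with at least one of them equal to $\mu$. Under the hypotheses of Theorem~\ref{t:main},
\[
\sum_{M<m\le2M}\Bigl|\sum_{x\le X}\prod_{j=1}^k\vartheta_j\bigl(x+d_j(m)\bigr)\Bigr|\lesssim_{\mathbf d,A}\frac{MX}{(\log M)^A}.
\]
\end{theorem}

The implied constants in Theorems \ref{t:main} and \ref{t:mobius} are ineffective. We do not treat patterns whose members have different orders of growth, nor relatively dense subsets of the primes.

\subsection{Methods and organization}

Everything rests on the following generalized von Neumann theorem.

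\begin{theorem}\label{t:control}
Let $\mathbf d$ be a pattern of size $a$. There is $s\ge2$ such that for every $A>0$ there is $B>0$ with the following property. Let $M$ be large, let $N$ be an integer with $\max_{M<m\le2M}d_k(m)\le N\le a(M)(\log M)^A$, and let $F_1,\dots,F_k:\Z\to\mathbb C$ be $1$-bounded and supported on $[N]$. If
\[
\EE_{M<m\le2M}\Bigl|\frac1N\sum_{x\in\Z}\prod_{j=1}^kF_j\bigl(x+d_j(m)\bigr)\Bigr|\ge(\log M)^{-A},
\]
then $\|F_j\|_{U^s[N]}\ge(\log M)^{-B}$ for every $j$.
\end{theorem}

Our starting point is the method of Fragkos \cite{Fra26} for ergodic averages along $\floor{p^c}$. There, $m^c$ is replaced by a Taylor polynomial on short intervals. An estimate that is uniform over all polynomials then replaces $\Lambda$ by its Cram\'er model, and a sieve finishes the argument. Taylor expansion of Hardy sequences also appears in \cite{FW09,Fr10,KM,KT}.

We follow this plan, but a single expansion is not enough. It controls the pattern only by a Gowers norm on intervals whose length is a small power of $N$. For the primes, uniformity is known in intervals of length $N^{5/8+\eps}$ \cite{MSTT}, and in almost all intervals of length $N^{1/3+\eps}$ \cite{MRSTT}. We therefore iterate. If the functions vary slowly at scale $Y$, then a Taylor error smaller than $Y$ is harmless. Fitting the degree and the length of the expansion to $Y$ yields a Gowers norm at scale $YM^\eta$. We then pass from that norm to functions that vary slowly at scale $YM^\eta$, and after boundedly many rounds we reach the scale $N$.

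Several other tools are borrowed. We use Bergelson's PET induction \cite{Ber87}, with bookkeeping of the kind found in \cite{DKS,KKL}. The passage between scales adapts the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}, which was developed for Hardy sequences in \cite{DKKST}. It uses the dual--difference interchange of Peluse and Prendiville \cite{PP}. As in \cite{MTW}, Leng's logarithmic savings \cite{Leng} let us work with the bounded function $\Lambda/\log N$, so that no pseudorandom majorant is needed.

Section~\ref{s:notation} fixes notation and states the arithmetic inputs. Section~\ref{s:local} proves the gain of one scale, and Section~\ref{s:global} proves Theorem~\ref{t:control}. Theorem~\ref{t:main} and its corollaries are proved in Section~\ref{s:main}, and Theorem~\ref{t:mobius} in Section~\ref{s:mobius}.

\section{Notation}\label{s:notation}

\subsection{General conventions}

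We put $[N]=\Z\cap[1,N]$, $[\pm N]=\Z\cap[-N,N]$ and $e(t)=e^{2\pi it}$. The symbol $\EE$ denotes an average, and $p$ is always prime. We write $U\lesssim V$ for $U=O(V)$, and $U\asymp V$ when $U\lesssim V\lesssim U$. Constants may depend on the pattern.

We write $U\lessapprox V$ if $U\le(\log M)^BV$ for some $B$, and $U\approx V$ if $U\lessapprox V\lessapprox U$. The exponent $B$ may depend on the pattern and on the exponents implicit in the hypotheses at hand. It never depends on $M$ or on the functions. We take $M$ large in terms of the same data. In particular, an error that is $\lessapprox M^{-\eta}$, with $\eta>0$ fixed, can be dropped from a quantity that is $\gtrapprox1$.

\subsection{Box norms and Gowers norms}

Let $G=\R/R\Z$ carry its Haar probability measure. For $\bu^0,\bu^1\in\R^s$ and $\omega\in\{0,1\}^s$, put $\bu^\omega=(u_i^{\omega_i})_{i\le s}$. Write $\Sigma\bu$ for the sum of the coordinates of $\bu$, and $\mathcal C$ for complex conjugation. For $\bZ=(Z_1,\dots,Z_s)\in(0,R]^s$ and bounded $f:G\to\mathbb C$, set
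\[
\Delta_{\bu^0,\bu^1}f(x):=\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(x+\Sigma\bu^\omega),\qquad
\|f\|_{\bZ}^{2^s}:=\EE_{\bu^0,\bu^1}\int_G\Delta_{\bu^0,\bu^1}f,
\]
where the $u_i^0,u_i^1$ are independent and uniform on $[0,Z_i]$. This quantity is invariant under translating or conjugating $f$, and under permuting the $Z_i$. Moreover,
\begin{equation}\label{eq:recursion}
\|f\|_Z=\bigl\|\EE_{u\in[0,Z]}f(\cdot+u)\bigr\|_{L^2(G)},\qquad
\|f\|_{\bZ,\bZ'}^{2^{s+s'}}=\EE_{\bu^0,\bu^1}\|\Delta_{\bu^0,\bu^1}f\|_{\bZ'}^{2^{s'}},
\end{equation}
where $\bZ'$ has $s'$ entries. We write $Z^{\times s}$ for $s$ copies of $Z$. The choice $\bZ=R^{\times s}$ gives the Gowers seminorm $\|f\|_{U^s(G)}$, which is nondecreasing in $s$.

Suppose that $b_1,\dots,b_s$ are $1$-bounded and that $b_i(\bu)$ does not depend on $u_i$. Then $s$ applications of Cauchy--Schwarz give, for any product probability measure,
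\begin{equation}\label{eq:box}
\Bigl|\EE_{\bu}\Phi(\bu)\prod_{i=1}^sb_i(\bu)\Bigr|^{2^s}\le\EE_{\bu^0,\bu^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Phi(\bu^\omega).
\end{equation}

For $F:\Z\to\mathbb C$, let $\|F\|_{U^s[N]}$ be the Gowers norm of $F1_{[N]}$ on $\Z/4N\Z$. This agrees with the usual normalization up to a factor $\asymp_s1$. The Fourier coefficients of an interval in $\Z/4N\Z$ have $\ell^1$ norm $O(\log N)$, and modulation preserves $U^s$ for $s\ge2$. Hence
\begin{equation}\label{eq:cutoff}
\|F1_{[X]}\|_{U^s[N]}\lesssim(\log N)\|F\|_{U^s[N]}\qquad(s\ge2,\ X\le N).
\end{equation}

\subsection{Cram\'er approximants and the sieve}

The Cram\'er approximant with cutoff $z$ is
\[
\Lambda_z(n):=\prod_{p<z}\frac p{p-1}1_{p\nmid n}.
\]
It satisfies $\Lambda_z\lesssim\log z$. The next statement is the fundamental lemma of sieve theory \cite[Lemma 6.3]{IK}, applied with level $X^{1/2}$.

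\begin{lemma}\label{l:sieve}
Let $2\le z\le\exp((\log X)^{1/9})$. For each $p<z$, let $\Omega_p$ be a set of at most $k$ classes modulo $p$. The number of $x\in[X]$ that avoid every $\Omega_p$ is
\[
X\prod_{p<z}\Bigl(1-\frac{|\Omega_p|}p\Bigr)+O_k\bigl(Xe^{-\sqrt{\log X}}\bigr).
\]
\end{lemma}

\subsection{Gowers uniformity of arithmetic functions}

The deep input is the following theorem of Leng \cite{Leng}. It rests on the quasipolynomial inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

\begin{proposition}\label{p:leng}
Let $s\ge2$, $B>0$ and $z=\exp((\log N)^{1/10})$. Then
\[
\|\Lambda-\Lambda_z\|_{U^s[N]}+\|\mu\|_{U^s[N]}\lesssim_{s,B}(\log N)^{-B}.
\]
\end{proposition}

\section{Analytic input for Hardy field patterns}\label{s:local}

Fix a pattern as in \eqref{eq:pattern}. We may enlarge its Hardy field $\mathcal H$ so that it contains $\log t$ and all real powers of $t$ \cite{Bos81}. Every element of a Hardy field has a limit in $[-\infty,\infty]$, so any two nonzero elements have comparable growth.

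\begin{lemma}\label{l:hardy}
Let $f\in\mathcal H$, and suppose that $|f|$ lies between two fixed powers of $t$.
\begin{enumerate}
\item We have $|f'(t)|\lesssim|f(t)|/t$, and $|f(t')|\asymp|f(t)|$ for $t\le t'\le3t$.
\item If $|f|\to\infty$, then $|f'(t)|\gtrsim|f(t)|/(t\log^2t)$. If in addition $g\in\mathcal H$ and $g/f\to\lambda$, then $g'/f'\to\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $tf'/f$ has a limit. By L'H\^opital's rule this limit equals $\lim\log|f|/\log t$, which is finite. This proves the first bound, and integrating it gives the rest of (1). If $t(\log^2t)f'/f$ were bounded, then $\log|f|$ would converge. This proves the bound in (2). The last assertion is L'H\^opital's rule again.
\end{proof}

Until the proof of Theorem~\ref{t:control}, we work on $G=\R/R\Z$ with $R\approx a(M)$ and study
\[
\A(f_1,\dots,f_k):=\EE_{M<m\le2M}\Bigl|\int_G\prod_{j=1}^kf_j\bigl(x+a_j(m)\bigr)\,dx\Bigr|.
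\]
Put
\[
\eta:=\frac{\eps}{4C+4},\qquad Y_l:=M^{l\eta},
\]
and let $L$ be the least integer with $a(t)\lesssim t^{(L+3)\eta}$. Then $L\ge1$, and
\begin{equation}\label{eq:scales}
Y_l\lesssim a(M)M^{-3\eta}\quad(l<L),\qquad a(M)\lesssim Y_LM^{3\eta}.
\end{equation}
In particular, $Y_L\le R$. A function on $G$ \emph{has level $l$} if it is $1$-bounded and has Lipschitz constant $\lessapprox Y_l^{-1}$. This property is preserved by translation, conjugation, averaging, and products of boundedly many factors.

We begin with linear patterns.

\begin{lemma}\label{l:linear}
Let $r\ge1$ be fixed, let $0<Z\le R$, and suppose that $|\beta_i|T\approx Z$ for $1\le i\le r$. If $f,g_1,\dots,g_r$ are $1$-bounded and
\[
\frac1T\int_0^T\Bigl|\int_Gf(x)\prod_{i=1}^rg_i(x+\beta_i\tau)\,dx\Bigr|\,d\tau\gtrapprox1,
\]
then $\|f\|_{Z^{\times(r+1)}}\gtrapprox1$.
\end{lemma}

\begin{proof}
Remove the absolute value by inserting a unimodular weight $c(\tau)$. Take $T'=T(\log M)^{-B}$ with $B$ large, so that $Z_i:=|\beta_i|T'\le Z/2$. Put $Z_0=Z/2$. Substitute
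\[
\tau\mapsto\tau+\tau_1+\dots+\tau_r,\qquad x\mapsto x+u-\beta_1\tau_1-\dots-\beta_r\tau_r,
\]
and average over $u\in[0,Z_0]$ and $\tau_i\in[0,T']$. The error is $O(T'/T)$, which is negligible for large $B$. The weight does not depend on $u$, and the factor $g_i$ does not depend on $\tau_i$. Applying \eqref{eq:box} for fixed $(x,\tau)$, and then H\"older's inequality, we get $\|f\|_{Z_0,\dots,Z_r}\gtrapprox1$.

By \eqref{eq:recursion}, $\|f\|_{Z_0,\dots,Z_r}^{2^{r+1}}$ is the average of a nonnegative function of $u_i^0-u_i^1$, for any one $i$. The law of this difference is at most $2Z/Z_i\lessapprox1$ times the corresponding law at scale $Z$. We may therefore replace the $Z_i$ by $Z$, one at a time.
\end{proof}

Polynomial patterns reduce to linear ones. It is important that only the top coefficients enter the resulting slopes.

\begin{lemma}\label{l:pet}
Given $k\ge2$, $D\ge1$ and $j_0\in[k]$, there are $b\ge0$ and $r\ge1$ with the following property. Let $1\le K\le H$, and let $f_1,\dots,f_k$ be $1$-bounded. Let $P_1,\dots,P_k$ be real polynomials of degree at most $D$, and let $\alpha_j$ be the coefficient of $n^D$ in $P_j$. Then
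\[
\Bigl(\EE_{n\in[H]}\Bigl|\int_G\prod_{j=1}^kf_j(x+P_j(n))\,dx\Bigr|\Bigr)^{2^b}
\lesssim_{k,D}\EE_{\bh\in[\pm K]^b}\EE_{n\in[H]}\Bigl|\int_Gf_{j_0}(x)\prod_{i=1}^rg_{i,\bh}\bigl(x+\beta_i(\bh)n\bigr)\,dx\Bigr|+\frac KH.
\]
Here each $g_{i,\bh}$ is a product of at most $2^b$ translates of the $f_j$ and their conjugates, and
\[
\beta_i(\bh)=D!\sum_{S\subseteq[b],\ |S|=D-1}\gamma_{i,S}\prod_{\nu\in S}h_\nu.
\]
Every $\gamma_{i,S}$ has the form $\alpha_j-\alpha_{j'}$, and for each $i$ there is an $S$ for which $j\ne j'$.
\end{lemma}

\begin{proof}
Put $\partial_hP(n)=P(n+h)-P(n)$ and $\partial_S=\prod_{\nu\in S}\partial_{h_\nu}$. A \emph{labeling at stage $b$} is a map $w$ from $\{S\subseteq[b]:|S|<D\}$ to $[k]$. To it we attach the polynomial
\[
P_w:=\sum_{|S|<D}\partial_SP_{w(S)}.
\]
For distinct labelings, let $\rho(w,w')=D-\min\{|S|:w(S)\ne w'(S)\}$, and let $\rho(w,w)=0$. This is an ultrametric with values in $\{0,\dots,D\}$.

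At stage $b$ we have a set $\W$ of labelings, a marked member $w_*$, and the quantity
\[
Q_b:=\EE_{\bh\in[\pm K]^b}\EE_{n\in[H]}\Bigl|\int_G\prod_{w\in\W}g_{w,\bh}(x+P_w(n))\,dx\Bigr|.
\]
Each $g_{w,\bh}$ is a product of at most $2^b$ translates of the $f_j$ and their conjugates, and $g_{w_*,\bh}$ is a single translate of $f_{j_0}$. At stage $0$, the labelings are the $k$ maps $\emptyset\mapsto j$.

\emph{One step.} Choose a pivot $v\in\W$ with $\rho(w_*,v)\ge2$, and put
\[
V_n(x):=\prod_{w\ne v}g_{w,\bh}\bigl(x+P_w(n)-P_v(n)\bigr).
\]
For fixed $\bh$, the average over $n$ in $Q_b$ is at most $\|\EE_nc_nV_n\|_2$ for suitable unimodular $c_n$. Van der Corput's inequality gives
\[
\bigl\|\EE_{n\in[H]}c_nV_n\bigr\|_2^2\lesssim\EE_{h\in[\pm K]}\EE_{n\in[H]}|\langle V_{n+h},V_n\rangle|+K/H.
\]
Write $h=h_{b+1}$, and translate $x$ by $P_v(n+h)$ in the inner product. The two copies of $g_{w,\bh}$ are then shifted by $P_w+\partial_hP_v$ and by $P_w+\partial_hP_w$. Up to terms independent of $n$, these polynomials are $P_{w^0}$ and $P_{w^1}$, where for $S\subseteq[b]$
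\[
w^0(S)=w^1(S)=w(S),\qquad w^0(S\cup\{b+1\})=v(S),\qquad w^1(S\cup\{b+1\})=w(S).
\]
We absorb the terms independent of $n$ into the functions. If $w^0=w^1$, we multiply the two functions together.

Let $\W'=\{w^0,w^1:w\in\W,\ w\ne v\}$. Let $\tilde v=v^0=v^1$, which is not in $\W'$. Directly from the definitions, for $w,w'\ne v$,
\begin{equation}\label{eq:distances}
\rho(w^0,\tilde v)=\rho(w^1,\tilde v)=\rho(w,v),\qquad \rho(w^0,w^1)=\rho(w,v)-1,\qquad \rho(w^0,w'^0)=\rho(w,w').
\end{equation}
Thus $w_*^0\ne w_*^1$, and we mark $w_*^1$. This defines stage $b+1$, and $Q_b^2\lesssim Q_{b+1}+K/H$.

\emph{Choice of pivots.} We maintain the condition that no member of $\W$ is farther from the pivot than $w_*$ is. At stage $0$, any unmarked pivot has this property. We stop as soon as $\rho(w_*,v)=1$.

For $1\le e\le D$, let $N_e(\W,v)$ count the classes into which the relation $\rho<e$ divides $\{w\in\W:\rho(w,v)=e\}$. By \eqref{eq:distances}, $N_e(\W',\tilde v)=N_e(\W,v)$ for every $e$. Let $e_0$ be the least distance from $\tilde v$ to $\W'$. Since $w_*^0$ and $w_*^1$ are equally far from $\tilde v$, this distance is attained by an unmarked member. Among such members, choose the next pivot $v'$ as far as possible from $w_*^1$.

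If $e_0<\rho(w_*^1,\tilde v)$, the ultrametric inequality shows that $w_*^1$ is still a farthest member from $v'$. Otherwise every unmarked member was a candidate for $v'$. In that case, for every $w\in\W'$,
\[
\rho(w,v')\le\max\bigl(\rho(w,w_*^1),\rho(w_*^1,v')\bigr)=\rho(w_*^1,v').
\]
So the condition is maintained. Passing from $\tilde v$ to $v'$ leaves $N_e$ unchanged for $e>e_0$, and lowers $N_{e_0}$ by one. Hence $(N_D,\dots,N_1)$ decreases lexicographically, and the process stops. The whole process depends only on $k$, $D$ and $j_0$.

At the last stage, all labelings agree on the sets of size less than $D-1$. For $w\ne w_*$, the difference $P_w-P_{w_*}$ therefore has degree at most one in $n$, with slope
\[
D!\sum_{|S|=D-1}\bigl(\alpha_{w(S)}-\alpha_{w_*(S)}\bigr)\prod_{\nu\in S}h_\nu.
\]
A final translation of $x$ gives the stated form.
\end{proof}

We now choose a Taylor expansion adapted to the level of the functions.

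\begin{proposition}[Gain of one scale]\label{p:local}
Let $0\le l<L$ and $j_0\in[k]$. There is $s\ge1$ such that, if $f_1,\dots,f_k$ have level $l$ and $\A(f_1,\dots,f_k)\gtrapprox1$, then $\|f_{j_0}\|_{Y_{l+1}^{\times s}}\gtrapprox1$.
\end{proposition}

\begin{proof}
Write $Y=Y_l$. Let $D$ be the least positive integer with $|a^{(D)}(t)|\lesssim t^{l\eta}$. All earlier derivatives of $a$ tend to infinity in modulus, so Lemma~\ref{l:hardy} shows that $D$ exists and that $D\le C$. Put $\alpha=|a^{(D)}(M)|\lesssim Y$. By the same lemma, $a_j^{(D)}/a^{(D)}\to\lambda_j$. Consequently, for $t\in[M,3M]$ and $i\ne j$,
\begin{equation}\label{eq:derivatives}
|a_i^{(D)}(t)-a_j^{(D)}(t)|\asymp\alpha,\qquad |a_j^{(D+1)}(t)|\lesssim\alpha/M.
\end{equation}

If $D\ge2$, then $|a^{(D-1)}(M)|\gtrsim Y$, so $\alpha\gtrapprox Y/M$. If $D=1$, then $\alpha\gtrapprox a(M)/M\gtrsim YM^{3\eta-1}$ by \eqref{eq:scales}. Since $(D+2)\eta\le1/2$, in both cases
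\[
1\lesssim(Y/\alpha)^{1/D}\lessapprox M^{1-(D+2)\eta}.
\]
With a large constant $B$ to be fixed below, set
\[
K:=(Y/\alpha)^{1/D}(\log M)^B,\qquad H:=KM^\eta.
\]
Then $\alpha K^D\approx Y$ and $H\lessapprox M^{1-(D+1)\eta}$.

Since $H/M$ is negligible, there is an integer $m_0\in(M,2M]$ such that the average defining $\A$, taken only over $m\in m_0+[H]$, is $\gtrapprox1$. Let $P_j(n)$ be the Taylor polynomial of degree $D$ of $n\mapsto a_j(m_0+n)$ at $0$. For $n\in[H]$, \eqref{eq:derivatives} gives
\[
|a_j(m_0+n)-P_j(n)|\lesssim\frac{\alpha H^{D+1}}M=\alpha K^DM^{D\eta}\,\frac HM\lessapprox YM^{-\eta}.
\]
The $f_j$ have level $l$, so we may replace $a_j(m_0+n)$ by $P_j(n)$. Lemma~\ref{l:pet} then yields
\begin{equation}\label{eq:afterpet}
\EE_{\bh\in[\pm K]^b}\EE_{n\in[H]}\Bigl|\int_Gf_{j_0}(x)\prod_{i=1}^rg_{i,\bh}\bigl(x+\beta_i(\bh)n\bigr)\,dx\Bigr|\ge(\log M)^{-A_1},
\end{equation}
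where the $g_{i,\bh}$ have level $l$. The exponent $A_1$ does not depend on $B$, because every error so far saves a power of $M$.

By \eqref{eq:derivatives}, each $\beta_i$ is a homogeneous multilinear form of degree $D-1$. Its coefficients are $O(\alpha)$, and at least one has modulus $\gtrsim\alpha$. For $0<\sigma<1$, it follows that
\[
\alpha(\sigma K)^{D-1}\lesssim|\beta_i(\bh)|\lesssim\alpha K^{D-1}
\]
outside a proportion $O(\sigma+1/K)$ of the $\bh$. To see the lower bound, induct on the degree. Write the form as $h_\nu\gamma_1+\gamma_2$, where $h_\nu$ occurs in a monomial with a large coefficient and $\gamma_1,\gamma_2$ do not involve $h_\nu$. Once the other variables are fixed, the form has modulus below $|\gamma_1|\sigma K$ only for $h_\nu$ in an interval of length $2\sigma K$.

Take $\sigma=(\log M)^{-A_1-1}$ and $B=A_1+2$. We can then fix $\bh$ so that the inner average in \eqref{eq:afterpet} is $\gtrapprox1$ and, for every $i$,
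\[
|\beta_i|\approx Y/K\lessapprox Y,\qquad |\beta_i|H\approx Y_{l+1}.
\]
By the first of these relations, the integral in \eqref{eq:afterpet} has Lipschitz constant $\lessapprox1$ as a function of a real variable $n$. Its modulus therefore has mean $\gtrapprox1$ over the real interval $[0,2H]$. Lemma~\ref{l:linear} with $Z=Y_{l+1}$ completes the proof.
\end{proof}

\section{Controlling Hardy field patterns via global $U^s$ norms}\label{s:global}

Let $\bl=(l_1,\dots,l_k)\in\{0,\dots,L\}^k$. We say that $\|f_j\|_{\bZ}$ \emph{controls $\A$ at $\bl$} if
\[
\A(f_1,\dots,f_k)\gtrapprox1\quad\Longrightarrow\quad\|f_j\|_{\bZ}\gtrapprox1
\]
whenever each $f_i$ has level $l_i$. We call $\bl$ \emph{good} if there is $s$ such that $\|f_j\|_{U^s(G)}$ controls $\A$ at $\bl$ for every $j$. Let $\mathbf e_j$ be the $j$th coordinate vector.

The next lemma trades one entry of a controlling norm for entries at the full scale $R$. The price is that control moves to another function.

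\begin{lemma}\label{l:trade}
Suppose that $l_j=l:=\min_il_i<L$ and that $\bl+\mathbf e_j$ is good. Let $Z\in\{Y_{l+1},R\}$, and let $\bZ$ be a tuple of fixed length $r\ge0$. If $\|f_j\|_{\bZ,Z}$ controls $\A$ at $\bl$, then there is $s\ge1$ such that $\|f_i\|_{\bZ,R^{\times s}}$ controls $\A$ at $\bl$ for every $i\ne j$.
\end{lemma}

\begin{proof}
Suppose that $\A(f_1,\dots,f_k)\gtrapprox1$. For suitable unimodular $c_m$, we have $\A(f_1,\dots,f_k)=\int_Gf_j\Psi$, where
\[
\Psi:=\EE_{M<m\le2M}\Psi_m,\qquad \Psi_m(x):=c_m\prod_{i\ne j}f_i\bigl(x+a_i(m)-a_j(m)\bigr).
\]
Hence $\|\Psi\|_2\gtrapprox1$. The function $\overline\Psi$ has level $l$, since $l$ is the least level. If we put it in place of $f_j$, the value of $\A$ is at least $\|\Psi\|_2^2$. The hypothesis therefore gives $\|\Psi\|_{\bZ,Z}\gtrapprox1$. By \eqref{eq:recursion}, this says that
\[
\EE_{\bu,\bu'}\int_G\Delta_{\bu,\bu'}\Psi(x)\,\chi_{\bu,\bu'}(x)\,dx\gtrapprox1,\qquad
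\chi_{\bu,\bu'}(x):=\EE_{v,v'\in[0,Z]}\overline{\Delta_{\bu,\bu'}\Psi(x+v-v')}.
\]
Each $\chi_{\bu,\bu'}$ is $1$-bounded with Lipschitz constant at most $2/Z$, so it has level $l+1$.

In the product $\Delta_{\bu,\bu'}\Psi(x)$, expand the single factor $\Psi(x+\Sigma\bu)$ as an average over $m$. Every other factor is independent of some coordinate of $\bu$. For fixed $(m,x,\bu')$, apply \eqref{eq:box} to
\[
\Phi(\bu)=\Psi_m(x+\Sigma\bu)\,\chi_{\bu,\bu'}(x).
\]
Averaging over $(m,x,\bu')$ and using H\"older's inequality, we obtain
\[
\EE_{\bu^0,\bu^1}\EE_m\int_G\Delta_{\bu^0,\bu^1}\Psi_m\cdot\chi'_{\bu^0,\bu^1}\gtrapprox1,\qquad
\chi'_{\bu^0,\bu^1}:=\EE_{\bu'}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}\chi_{\bu^\omega,\bu'}.
\]
When $r=0$ there are no variables $\bu$, and this step is vacuous.

The function $\chi'_{\bu^0,\bu^1}$ has level $l+1$ and does not depend on $m$. Consider the tuple with $\chi'_{\bu^0,\bu^1}$ in position $j$ and $\Delta_{\bu^0,\bu^1}f_i$ in each position $i\ne j$. Its levels are $\bl+\mathbf e_j$. By the last display, its value of $\A$ is $\gtrapprox1$ for a set of $(\bu^0,\bu^1)$ of probability $\gtrapprox1$. Since $\bl+\mathbf e_j$ is good, on this set we have $\|\Delta_{\bu^0,\bu^1}f_i\|_{U^s(G)}\gtrapprox1$. Now apply \eqref{eq:recursion}.
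\end{proof}

\begin{proposition}\label{p:good}
Every $\bl\in\{0,\dots,L\}^k$ is good.
\end{proposition}

\begin{proof}
We use downward induction on $l_1+\dots+l_k$. Let the $f_i$ have levels $l_i$, and suppose that $\A(f_1,\dots,f_k)\gtrapprox1$.

\emph{All levels equal $L$.} By \eqref{eq:pattern} and \eqref{eq:scales},
\[
|a_j(m)-\lambda_ja(m)|\lesssim Y_LM^{3\eta-\eps}\le Y_LM^{-\eta}.
\]
Thus $\EE_m|\Theta(a(m))|\gtrapprox1$, where $\Theta(\tau):=\int_G\prod_jf_j(x+\lambda_j\tau)\,dx$. On $[M,3M]$ we have $a'\approx a(M)/M\lesssim Y_L$. Therefore $\Theta\circ a$ has Lipschitz constant $\lessapprox1$ there, and
\[
1\lessapprox\frac1M\int_M^{3M}|\Theta(a(t))|\,dt\lessapprox\frac1{a(3M)}\int_0^{a(3M)}|\Theta(\tau)|\,d\tau.
\]
For any $j$, apply Lemma~\ref{l:linear} with $f=f_j$, slopes $\lambda_i-\lambda_j$, $T=a(3M)$ and $Z=R$. This gives $\|f_j\|_{U^k(G)}\gtrapprox1$.

From now on, let $l:=\min_il_i<L$.

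\emph{The minimum is attained at exactly one index $j$.} Put $Z=Y_{l+1}(\log M)^{-B}$ and $\tilde f_j=\EE_{u\in[0,Z]}f_j(\cdot+u)$. This function has level $l+1$. Translate $x$ by $u\in[0,Z]$ in each integral defining $\A$. The functions $f_i$ with $i\ne j$ have level $l+1$, so for large $B$ they change negligibly. Hence $\A$ is still $\gtrapprox1$ after $f_j$ is replaced by $\tilde f_j$. By induction, $\tilde f_j$ and all the other $f_i$ have $U^s(G)$ norm $\gtrapprox1$. The triangle inequality gives $\|f_j\|_{U^s(G)}\ge\|\tilde f_j\|_{U^s(G)}$, so $\bl$ is good.

\emph{The minimum is attained at two indices $j\ne j'$.} By induction, $\bl+\mathbf e_j$ and $\bl+\mathbf e_{j'}$ are good. By Proposition~\ref{p:local}, $\|f_j\|_{Y_{l+1}^{\times s}}$ controls $\A$ at $\bl$ for some $s$. Apply Lemma~\ref{l:trade} with $Z=Y_{l+1}$, passing alternately from $j$ to $j'$ and from $j'$ to $j$. Each application removes one entry $Y_{l+1}$ and adds only entries equal to $R$. After $s$ applications, $\A$ is controlled at $\bl$ by a global Gowers norm of $f_j$ or of $f_{j'}$. One more application, with $Z=R$, gives control by a global Gowers norm of each remaining function. By monotonicity, a single degree works for all of them.
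\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:control}]
Take $R=4N\approx a(M)$, and regard the $F_j$ as functions on $\Z/R\Z$. The sums in the hypothesis are unchanged, since $0\le d_j(m)\le N$.

The vectors $(a_j(m)-d_j(m))_{j\le k}$ are bounded. By the pigeonhole principle, there are $\theta_1,\dots,\theta_k$ such that the $m$ satisfying
\[
\delta_j(m):=a_j(m)-d_j(m)-\theta_j\in[0,1/20]\qquad(1\le j\le k)
\]
contribute $\gtrapprox1$ to the average in the hypothesis. Fix a Lipschitz function $\psi$ with $1_{[-1/10,1/10]}\le\psi\le1_{[-1/5,1/5]}$, and put
\[
f_j(x):=\sum_{n\in\Z}F_j(n\bmod R)\,\psi(x-n-\theta_j).
\]
These functions on $G$ have level $0$. For $m$ as above, the support of $\psi$ gives the identity
\[
\int_G\prod_jf_j(x+a_j(m))\,dx=\frac{\kappa_m}R\sum_{x\in\Z/R\Z}\prod_jF_j(x+d_j(m)),\qquad
\kappa_m:=\int_\R\prod_j\psi(y+\delta_j(m))\,dy\ge\frac1{10}.
\]
So $\A(f_1,\dots,f_k)\gtrapprox1$. Proposition~\ref{p:good} with $\bl=(0,\dots,0)$ gives $\|f_j\|_{U^s(G)}\gtrapprox1$ for every $j$, and we may assume that $s\ge2$.

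If every vertex of a parallelepiped lies within $1/5$ of an integer, then those integers also form a parallelepiped. Indeed, their alternating sum over any two-dimensional face is an integer of modulus at most $4/5$. It follows that
\[
\|f_j\|_{U^s(G)}^{2^s}=\|F_j\|_{U^s[N]}^{2^s}\int_{\R^{s+1}}\prod_{\omega\in\{0,1\}^s}\psi(y+\omega\cdot\mathbf v)\,dy\,d\mathbf v\le\|F_j\|_{U^s[N]}^{2^s}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $N=\lceil X+\max_{M<m\le2M}d_k(m)\rceil$ and $z=\exp((\log N)^{1/10})$. Then $N\asymp X$ and $\log N\asymp\log M$. Write
\[
\prod_{j=1}^k\Lambda(x+d_j(m))-\prod_{j=1}^k\Lambda_z(x+d_j(m))
\]
as a telescoping sum of $k$ products. In each product, one factor is $\Lambda-\Lambda_z$ and the others are $\Lambda$ or $\Lambda_z$. Since $d_1=0$, the cutoff $x\in[X]$ can be attached to the first factor. The other factors may be restricted to $[N]$.

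After division by $O(\log N)$, every factor is $1$-bounded. By Proposition~\ref{p:leng} and \eqref{eq:cutoff}, the factor containing $\Lambda-\Lambda_z$ has $U^s[N]$ norm $O_B((\log M)^{-B})$ for every $B$. Theorem~\ref{t:control}, applied with $A+k$ in place of $A$, now gives
\begin{equation}\label{eq:tomodel}
\sum_{M<m\le2M}\Bigl|\sum_{x\le X}\Bigl(\prod_j\Lambda(x+d_j(m))-\prod_j\Lambda_z(x+d_j(m))\Bigr)\Bigr|\lesssim_A\frac{MX}{(\log M)^A}.
\end{equation}

Fix $m$, and apply Lemma~\ref{l:sieve} with $\Omega_p=\{-d_j(m)\bmod p:j\le k\}$. This yields
\[
\sum_{x\le X}\prod_j\Lambda_z(x+d_j(m))=X\prod_{p<z}\beta_p(\mathbf d(m))+O\bigl(X(\log z)^ke^{-\sqrt{\log X}}\bigr).
\]
For large $M$, the $d_j(m)$ are distinct. For $p\ge z$ we have $\beta_p=1+O(p^{-2})$ unless $p$ divides some $d_i(m)-d_j(m)$. There are $O(\log X)$ such primes, and for them $\beta_p=1+O(1/p)$. Hence
\[
\prod_{p\ge z}\beta_p=1+O\bigl((\log X)/z\bigr),\qquad\prod_{p<z}\beta_p\lesssim(\log z)^k.
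\]
So the model sum equals $\Sing(\mathbf d(m))X+O_A(X(\log M)^{-A})$. Together with \eqref{eq:tomodel}, this proves the theorem.
\end{proof}

For the corollaries, write $\beta_p(d)$ and $\Sing(d)$ for the quantities attached to the tuple $(0,d,\dots,(k-1)d)$.

\begin{proof}[Proof of Corollary~\ref{c:exist}]
Taking $P=0$ shows that $a\to\infty$. Suppose first that $a(t)\lesssim t^{1/3}$. Then $a'(t)\lesssim t^{-2/3}$, so $\floor{a(t)}$ takes each large integer value on an interval $[t_0,t_1)$ with $t_1-t_0\gtrsim t_0^{2/3}$. Such an interval contains a prime, by Ingham's theorem \cite{Ing}. By \cite{GT08}, $k$-term progressions of primes have arbitrarily large differences, and the corollary follows in this case.

Otherwise $a(t)\gtrsim t^{1/3}$, and $d_j(m)=(j-1)\floor{a(m)}$ is a pattern of size $a$. Put $W=\prod_{p\le k}p$. If $W\mid d$, then $\Sing(d)\gtrsim_k1$. We claim that there are arbitrarily large $M$ for which
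\begin{equation}\label{eq:local}
\#\{p\in(M,2M]:W\mid\floor{a(p)}\}\gtrsim M/\log M.
\end{equation}

Suppose that $|a-P|/\log t\to\infty$ for every $P\in\mathbb Q[t]$. The same then holds for $a/W$. Bergelson, Kolesnik and Son \cite{BKS} proved that a Hardy field function of polynomial growth with this property is equidistributed modulo one along the primes. Applied to $a/W$, this gives \eqref{eq:local}.

In the remaining case, $a=P+g$ with $P\in\mathbb Q[t]$, $|g|\to\infty$ and $|g|\lesssim\log t$. By L'H\^opital's rule, $|g'|\lesssim1/t$. Choose $q$ so that $P(n)-P(1)\in W\Z$ whenever $n\equiv1\pmod q$. There are arbitrarily large real $M$ with $P(1)+g(M)\in\frac12+W\Z$. For a small fixed $\kappa>0$, the function $g$ varies by less than $1/2$ on $[M,(1+\kappa)M]$. Every prime $p\equiv1\pmod q$ in this interval therefore satisfies $W\mid\floor{a(p)}$. The prime number theorem in progressions gives \eqref{eq:local}.

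Now apply Theorem~\ref{t:main} with $A=2$ and $X=a(M)$. Some prime $p$ counted in \eqref{eq:local} satisfies
\[
\sum_{x\le X}\prod_{j=0}^{k-1}\Lambda\bigl(x+j\floor{a(p)}\bigr)\gtrsim X.
\]
Terms that involve a proper prime power contribute $O(X^{1/2}(\log X)^k)$. So one of these progressions consists of primes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:count}]
We have $\Sing(d)\lesssim(\log\log M)^k$ for $1\le d\le M^c$. Discard the terms with $m\le M(\log M)^{-k-1}$ trivially, and apply Theorem~\ref{t:main} with $X=M^c$ to the remaining dyadic ranges of $m$. The sum in the corollary becomes
\[
M^c\sum_{m\le M}\Lambda(m)\Sing(\floor{m^c})+o(M^{1+c}).
\]
Choose $m\le M$ at random with probability proportional to $\Lambda(m)$, and put $d=\floor{m^c}$. It remains to prove that $\mathbf E\,\Sing(d)\to\Sing_k$.

By \cite[Lemma 3.3 and Proposition 4.2]{Fra26}, for every $A>0$ and uniformly in $|\xi|\le1/2$,
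\[
\frac1M\sum_{m\le M}\Lambda(m)e(\xi\floor{m^c})=\frac1M\int_1^Me(\xi t^c)\,dt+O_A\bigl((\log M)^{-A}\bigr).
\]
For $\xi\ne0$, the integral is $O(1/|\xi|)$. Thus, for $q\le(\log M)^2$, the integer $d$ lies in any given class modulo $q$ with probability $1/q+O((\log M)^{-2})$.

Put $\Sing_{\le y}(d)=\prod_{p\le y}\beta_p(d)\lesssim(\log y)^k$. For $p>k$ we have $\log\beta_p(d)=O(p^{-2}+p^{-1}1_{p\mid d})$. Hence, for $k<y\le y'\le\min(y^2,(\log M)^2)$,
\[
\mathbf E\,|\Sing_{\le y'}(d)-\Sing_{\le y}(d)|\lesssim(\log y)^k\sum_{y<p\le y'}\Bigl(\frac1{p^2}+\frac{\mathbf P(p\mid d)}p\Bigr)\lesssim\frac{(\log y)^k}y.
\]
The primes above $(\log M)^2$ change $\Sing(d)$ by a factor $1+O(1/\log M)$. Summing along $y,y^2,y^4,\dots$, we find that for fixed $y$
\[
\mathbf E\,|\Sing(d)-\Sing_{\le y}(d)|\lesssim\frac{(\log y)^k}y+o(1).
\]
For fixed $y$, equidistribution also gives $\mathbf E\,\Sing_{\le y}(d)\to\prod_{p\le y}\EE_{n\bmod p}\beta_p(n)$. The average $\EE_{n\bmod p}\beta_p(n)$ is the factor at $p$ in the definition of $\Sing_k$. Letting $y\to\infty$ finishes the proof.
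\end{proof}

\section{M\"obius correlations}\label{s:mobius}

\begin{proof}[Proof of Theorem~\ref{t:mobius}]
Take $N$ as in the proof of Theorem~\ref{t:main}, and set
\[
F_1:=\frac{\vartheta_11_{[X]}}{\log N},\qquad F_j:=\frac{\vartheta_j1_{[N]}}{\log N}\quad(2\le j\le k).
\]
These functions are $1$-bounded. Choose $j$ with $\vartheta_j=\mu$. By Proposition~\ref{p:leng} and \eqref{eq:cutoff}, $\|F_j\|_{U^s[N]}\lesssim_B(\log M)^{-B}$ for every $B$. By Theorem~\ref{t:control}, for large $M$ the average in that theorem is less than $(\log M)^{-A-k}$. Multiplying by $MN(\log N)^k$ gives the stated bound.
\end{proof}

\end{document}
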